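\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{ques}[equation]{Question}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
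\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\def\ldp{\mathopen{(\!(}} \def\rdp{\mathclose{)\!)}}

\begin{document}
\title[Attaining the Golod--Shafarevich bound]{Finite $p$-groups and nilpotent Lie algebras attaining the Golod--Shafarevich bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Golod--Shafarevich inequality $r>d^2/4$ is best possible for every $d\geq 40$. There are nilpotent Lie algebras over $\Q$, and finite $p$-groups for all sufficiently large $p$, minimally generated by $d$ elements and having $\lfloor d^2/4\rfloor+1$ relations. The general construction of Wisliceny needs about $d/2$ more. Our Lie algebras come from deforming a product of two free Lie algebras and imposing one further relation. A key step divides a consequence of this relation by the deformation parameter, which resembles Schedler's construction of torsion classes for preprojective algebras.
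\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $G$ be a nontrivial finite $p$-group. The numbers $d(G):=\dim H^1(G,\F_p)$ and $r(G):=\dim H^2(G,\F_p)$ count the generators and relations in a minimal presentation of $G$ as a pro-$p$ group. The theorem of Golod and Shafarevich \cite{GS}, as sharpened by Gasch\"utz and Vinberg (see \cite{Ro,V}), states that
\begin{equation}\label{gs}
r(G)>d(G)^2/4. \tag{$*$}
\end{equation}
Write $r_d:=\lfloor d^2/4\rfloor+1$ for the least number of relations that \eqref{gs} allows.

For very small $d$ this number is attained. For instance, $r_3=3$, and Mennicke's presentation \cite{M}
\[
\langle x,y,z \mid y^{-1}xy=x^{1+p},\ z^{-1}yz=y^{1+p},\ x^{-1}zx=z^{1+p}\rangle
\]
defines a finite group. The general question has been studied since the 1960s; see \cite{E} for background.

\begin{ques}\label{q}
Given $d$, is there a finite $p$-group with $d(G)=d$ and $r(G)=r_d$?
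\end{ques}

Kostrikin \cite{Kos} constructed groups with about $d^2/3$ relations. Wisliceny \cite{W} reduced this to $d^2/4+d/2+O(1)$, so the constant $1/4$ in \eqref{gs} is correct. Examples with few relations have also been found for particular small $d$ \cite{HN,NSW}. To our knowledge, Wisliceny's linear term has not been improved in general, and Question \ref{q} has been answered for only finitely many $d$. We answer it for all but finitely many.

\begin{thm}\label{mtg}
Let $d\geq 40$. For all but finitely many primes $p$, there is a finite $p$-group $G$ with $d(G)=d$ and $r(G)=\lfloor d^2/4\rfloor+1$.
\end{thm}

\begin{rem}
The set of excluded primes depends on $d$, and we do not bound it. Thus we do not settle the question for a fixed prime and large $d$. We also prove nothing for $d<40$; the number $40$ comes from the dimension count in \S\ref{countsec}.
\end{rem}

\subsection{Lie algebra version}
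Theorem \ref{mtg} is a consequence of the corresponding result for Lie algebras. A finite-dimensional nilpotent Lie algebra $\fg$ with $\dim H_1(\fg)=d\geq 3$ satisfies $\dim H_2(\fg)>d^2/4$, by a theorem of Koch \cite{Ko}. Wisliceny's construction applies to Lie algebras as well, and leaves the same gap. Constructions for the parallel problem on associative algebras \cite{A,IS} use relations which are not skew-symmetric, so they do not give Lie algebras.

\begin{thm}\label{mt}
Let $d\geq 40$. There is a Lie ring $\fg$, defined over $\Z$ by $d$ generators and $\lfloor d^2/4\rfloor+1$ homogeneous quadratic relations, such that $\fg\otimes\kk$ is finite-dimensional for every field $\kk$ whose characteristic is zero or sufficiently large.
\end{thm}

The algebra $\fg\otimes\kk$ is positively graded, hence nilpotent. By Koch's inequality its second Betti number is exactly $r_d$. Vanishing in a given degree is a Zariski open condition on the relations, and it persists when relations are added. This gives the first part of the following corollary. The second follows from the theorems of Malcev and Nomizu \cite{N}, which realize the cohomology of a rational nilpotent Lie algebra by a compact nilmanifold.

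\begin{cor}
Let $d\geq 40$.
\begin{enumerate}
\item[(i)] In characteristic zero, the Lie algebra with $d$ generators and $r$ generic quadratic relations is finite-dimensional if and only if $r>d^2/4$.
\item[(ii)] The least second Betti number of a compact nilmanifold with first Betti number $d$ is $\lfloor d^2/4\rfloor+1$.
\end{enumerate}
\end{cor}

\subsection{Strategy of proof of Theorem \ref{mt}}
Write $F(V)$ for the free Lie algebra on a vector space $V$. If $\dim A=\lfloor d/2\rfloor$ and $\dim B=\lceil d/2\rceil$, then $F(A)\times F(B)$ has $r_d-1$ relations. We deform these, and add one more:
\begin{equation}\label{introrels}
[a,b]=\eps\,\phi_a(b)-\eps\,\psi_b(a)\quad(a\in A,\ b\in B),\qquad [b_1,b_2]=\theta\,[a_1,a_2].
\end{equation}
Here $\phi_a$ and $\psi_b$ are derivations of degree one of $F(B)$ and $F(A)$, respectively, $\theta$ is a scalar, and $\eps$ is a formal parameter. The fiber at $\eps=0$ is infinite-dimensional. We must show that in high degrees it is entirely due to $\eps$-torsion.

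Our way of producing torsion resembles one in Schedler's paper \cite{S}. There, for the preprojective relation $\rho=\sum[x_i,y_i]$, the cyclic word $[\rho^p]$ is divisible by $p$. The divided class $\frac1p[\rho^p]$ is then a torsion element of the zeroth Hochschild homology, and such classes account for the jump in dimension in characteristic $p$. Our construction has $\eps$ in place of $p$. The derivations are chosen so that, after rescaling $A$, a consequence of the last relation in \eqref{introrels} becomes divisible by $\eps^2$. Dividing it gives a new relation in the flat limit. We also split off a pair of generators $x,y$ and treat the other generators by a filtration. No theorem of \cite{S} is needed.

The divided relation is the source of the derivation $\Theta$ in the following result, which is the technical core of the paper.

\begin{thm}\label{ost}
Let $V$ be a complex vector space of dimension $g\geq 20$. There are linearly independent $x,y\in V$, and a family $\cD=(P,Q,\ldots)$ of $g-1$ derivations of $F(V)$ of degree one, such that:
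\begin{enumerate}
\item[(i)] $P^2[x,y]=0$;
\item[(ii)] with $\Theta:=(\ad P)^3Q$, the smallest $\cD$-stable ideal of $F(V)$ containing $[x,y]$ and $\Theta(V)$ has finite codimension.
\end{enumerate}
\end{thm}

The argument has three parts.
\begin{enumerate}
\item We choose $\cD$ so that the relation $[x,y]=0$ makes the \emph{ideals} generated by $x$ and $y$ commute. In a just infinite quotient which is not solvable, one of $x,y$ must then vanish. Differentiating the vanishing generator gives a new commuting pair, and the process repeats until the quotient is abelian.
\item The relation $[x,y]=0$ alone leaves infinite-dimensional solvable quotients. We show that the relations $\Theta(V)=0$ remove them. This completes the proof of Theorem \ref{ost}.
\item We apply Theorem \ref{ost} to both factors in \eqref{introrels}. In high degrees, it follows that every Lie monomial in $B$ is $\eps$ times an integral combination of Lie monomials in $A$, and vice versa. Nakayama's lemma finishes the proof.
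\end{enumerate}
Part (3) is analogous to the normal subgroup theorem for lattices in products of trees \cite{BM}, where a quotient is shown to be finite by examining the two factors separately.

\subsection{Outline of the paper}
In \S\ref{gpsec} we deduce Theorem \ref{mtg} from Theorem \ref{mt}. In \S\ref{idsec} we prove two general lemmas on commuting ideals. We define the family $\cD$ and carry out part (1) in \S\ref{dersec}, and part (2) in \S\ref{countsec}. The proofs of Theorems \ref{ost} and \ref{mt} are completed in \S\ref{finsec}. The appendix contains the criterion for finiteness of solvable quotients used in part (2).

\subsection{Notation and Definitions}
From \S\ref{idsec} on, the base field is $\C$ unless we say otherwise. We grade $F(V)$ with $V$ in degree one, and identify $F(V)_2$ with $\Lambda^2V$. A derivation of degree one is thus determined by an arbitrary linear map $V\to\Lambda^2V$. A graded ideal has finite codimension if and only if it contains $F(V)_n$ for some $n\geq1$.

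Let $\cD$ be a finite family of derivations of degree one. An ideal is \emph{stable} if every member of $\cD$ preserves it. We write $\ldp S\rdp_\cD$ for the smallest stable ideal containing a set $S$ of homogeneous elements; it is graded.

A quotient $\fq$ of $F(V)$ by a stable graded ideal is \emph{just infinite} if it is infinite-dimensional and all its nonzero stable graded ideals have finite codimension. By Zorn's lemma and the criterion above, every stable graded ideal of infinite codimension is contained in one with just infinite quotient.

\section{Relation to pro-$p$ groups}\label{gpsec}

A quadratic presentation of a finite-dimensional Lie algebra over $\F_p$ lifts to presentations of $p$-adic analytic groups. We show that almost every lift defines a finite group, by the standard method of counting surjections from a random pro-$p$ group (cf.~\cite{Bo}). We need the following known fact (cf.~\cite{KLP}).

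\begin{lemma}\label{countable}
There is a countable set of infinite pro-$p$ groups such that every infinite $p$-adic analytic pro-$p$ group $G$ maps onto one of them.
\end{lemma}
\begin{proof}
Let $\fl\neq0$ be the Lie algebra of $G$ over $\Q_p$. If $\fl$ is not solvable, let $\fs$ be its quotient by its radical. All derivations of $\fs$ are inner, so the adjoint action maps $G$ onto a compact open subgroup of $\Aut(\fs)$. There are countably many semisimple Lie algebras over $\Q_p$. Each $\Aut(\fs)$ is second countable, so it has countably many compact open subsets.

If $\fl$ is solvable, then $\fl\neq[\fl,\fl]$, so an open normal uniform subgroup $H$ of $G$ has infinite abelianization. Let $M\cong\Z_p^k$, $k\geq1$, be the torsion-free quotient of this abelianization. Then $G$ maps onto an extension of the finite group $G/H$ by $M$. There are countably many such extensions, because a finite group has finitely many $\Z_p$-lattices of each rank, each with finite $H^2$.
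\end{proof}

\begin{prop}\label{lift}
Let $r>d$, and suppose that $\rho_1,\ldots,\rho_r\in\Lambda^2\F_p^d$ define a finite-dimensional Lie algebra $\fg$ over $\F_p$. Then there is a finite $p$-group $G$ with $d(G)=d$ and $r(G)\leq r$.
\end{prop}
\begin{proof}
Let $\Phi$ be the free pro-$p$ group on $s_1,\ldots,s_d$. Its completed group algebra over $\F_p$ is the algebra of noncommutative power series in the elements $s_j-1$. View the $\rho_i$ as combinations of commutators of these variables. Let $\Omega\subset\Phi^r$ be the set of tuples $\omega=(\omega_i)$ such that $\omega_i-1\equiv\rho_i$ modulo terms of degree at least three. This set is open, and it contains a tuple of products of commutators of the $s_j$. So it has positive Haar measure.

For $\omega\in\Phi^r$, let $G_\omega$ be the pro-$p$ group with generators $s_j$ and relators $\omega_i$. If $\omega\in\Omega$, then $d(G_\omega)=d$ and $r(G_\omega)\leq r$. Moreover, the associated graded algebra of $\F_p[[G_\omega]]$, for the powers of the augmentation ideal, is a quotient of the enveloping algebra $U(\fg)$. It therefore has polynomial growth. By Lazard's theorem, a finitely generated pro-$p$ group with this property is $p$-adic analytic (\cite[Appendice A.3]{L}; see also \cite[Chapters 11 and 12]{DDMS}).

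Let $\bar K$ be a finite $p$-group. There are at most $|\bar K|^d$ surjections $\Phi\to\bar K$, and the tuples killed by any one of them have measure $|\bar K|^{-r}$. Hence the set of $\omega$ for which $G_\omega$ maps onto $\bar K$ has measure at most $|\bar K|^{d-r}$. Since $r>d$, the set of $\omega$ for which $G_\omega$ maps onto a given infinite pro-$p$ group has measure zero. By Lemma \ref{countable}, $G_\omega$ is finite for almost every $\omega\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mtg}, assuming Theorem \ref{mt}]
Apply Proposition \ref{lift} to $\fg\otimes\F_p$ for large $p$. The resulting group has $r(G)\leq r_d$, and \eqref{gs} forces equality.
\end{proof}

\section{Commuting ideals}\label{idsec}

\subsection{From commuting generators to commuting ideals}
The first lemma shows that one derivation for each remaining generator suffices to spread a single commutation relation over two ideals.

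\begin{lemma}\label{comm}
Let $\fq$ be a graded Lie algebra generated by elements $c,c'$ and a finite family $L$, all of degree one. Let $\F\subset\C$ be a subfield, let $\lambda'\in\F$, and let $\lambda\in\C$ be transcendental over $\F$. Suppose that for each $l\in L$ there is a derivation $E_l$ of $\fq$ such that
\[
E_l(c)=\lambda[l,c],\qquad E_l(c')=\lambda'[l,c'],
\]
and such that each $E_l(l')$, $l'\in L$, is an $\F$-linear combination of brackets of two generators. If $[c,c']=0$, then the ideals generated by $c$ and $c'$ commute.
\end{lemma}
\begin{proof}
Call these ideals $I$ and $I'$, and put $\fn:=I+I'$ and $\fk:=[I,I']$. All four ideals are preserved by the $E_l$. The free associative algebra $T$ on $L$ acts on $\fq$ through $\ad$, and
\[
I=Tc+[\fn,I],\qquad I'=Tc'+[\fn,I'].
\]
The Jacobi identity gives $[[I,I],I']\subseteq[I,\fk]$, and clearly $[[I',I],I']=[I',\fk]$. So $[[\fn,I],I']\subseteq[\fn,\fk]$. Likewise $[I,[\fn,I']]\subseteq[\fn,\fk]$. Hence the map
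\[
\beta:T\otimes T\to\fk/[\fn,\fk],\qquad s\otimes s'\mapsto[sc,s'c'],
\]
is surjective. We claim that it is zero. Then $\fk=[\fn,\fk]$, and so $\fk=0$ by the grading.

Let $\bar E_l$ be the derivation of $T$ obtained from the given expressions for the $E_l(l')$ by deleting all terms containing $c$ or $c'$. For $s\in T$ we have
\[
E_l(sc)\equiv(\bar E_l(s)+\lambda sl)\,c\pmod{[\fn,I]},
\]
and similarly for $c'$. Thus $\ker\beta$, which contains $1\otimes1$, is preserved by the operators
\begin{align*}
\Delta_l(s\otimes s')&:=ls\otimes s'+s\otimes ls',\\
\Gamma_l(s\otimes s')&:=\lambda\,sl\otimes s'+\lambda'\,s\otimes s'l+\bar E_l(s)\otimes s'+s\otimes\bar E_l(s').
\end{align*}

Fix $n$, and consider the vectors
\begin{equation}\label{vectors}
\Delta_{l_1}\cdots\Delta_{l_i}\Gamma_{m_1}\cdots\Gamma_{m_j}(1\otimes1),\qquad i+j=n,\quad l_k,m_k\in L.
\end{equation}
Their number is $\dim(T\otimes T)_n$. Each is a polynomial in $\lambda$ over $\F$ of degree at most $j$, and its coefficient of $\lambda^j$ is
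\[
\Delta_{l_1}\cdots\Delta_{l_i}(m_j\cdots m_1\otimes1)=m_j\cdots m_1\otimes l_1\cdots l_i+(\text{terms with a longer first factor}).
\]
These coefficients form a basis of $(T\otimes T)_n$, by triangularity. So the determinant of the vectors \eqref{vectors} is the value at $\lambda$ of a nonzero polynomial over $\F$. It is therefore nonzero, and $\beta=0$.
\end{proof}

\subsection{Just infinite quotients}
The point of the next lemma is that the ideals in it need not be stable. It rests on the classical fact that derivations preserve the solvable radical in characteristic zero, whose proof we include.

\begin{lemma}\label{prime}
Let $\fq$ be a just infinite quotient of $F(V)$ with respect to a family $\cD$, and suppose that $\fq$ is not solvable. If two graded ideals of $\fq$ commute, then one of them is zero.
\end{lemma}
\begin{proof}
Let $I$ be a solvable ideal and $D$ a derivation. The Leibniz rule shows that $I+DI$ is an ideal. We claim that it is solvable. Since $e^{tD}$ is an automorphism of $\fq[[t]]$, the ideal $I[[t]]+e^{tD}(I[[t]])$ is solvable. For $i,i'\in I$, it contains
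\[
ti+e^{tD}i'-i'=t(i+Di')+O(t^2).
\]
Substitute such elements into the multilinear identity expressing solvability, and take the lowest possible power of $t$. This shows that $I+DI$ satisfies the same identity.

Suppose that $I_0$ is a nonzero solvable graded ideal. By the claim, the graded ideals $I_{k+1}:=I_k+\sum_{D\in\cD}DI_k$ are all solvable. Their union is stable, so it contains some $\fq_n$. Then some $I_k$ contains $\fq_n$, and $\fq$ is solvable, contrary to assumption. So $\fq$ has no nonzero solvable graded ideal.

Now let $I,I'$ be commuting graded ideals with $I\neq0$. The centralizer $Z$ of $I'$ is a nonzero graded ideal. The ideal $Z\cap I'$ is abelian, hence zero. For $z\in Z$, $i'\in I'$ and $D\in\cD$,
\[
[Dz,i']=-[z,Di']\in I'\cap Z=0.
\]
So $Z$ is stable, and has finite codimension. Then $I'$ is finite-dimensional, hence nilpotent, hence zero.
\end{proof}

\section{The derivations, and the non-solvable case}\label{dersec}

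\subsection{Definition of the family}
Let $\dim V=g\geq20$ and $h:=\lfloor g/2\rfloor$. Fix a basis of $V$ consisting of $x_1,y_1,\ldots,x_h,y_h$, together with one more vector $z$ if $g$ is odd. We call these vectors the \emph{generators}. We say that $x_i$ and $y_i$ have \emph{level} $i$, and that $z$ has level $h+1$. Put
\[
\sigma_i:=x_i+y_i,\qquad\tau_i:=\sigma_1+\cdots+\sigma_i,\qquad\tau_0:=0.
\]

\begin{defn}\label{famdef}
The family $\cD$ has one derivation $D_b$ for each generator $b\neq x_1$. For each generator $c$ of level $i\leq h$, choose a scalar $\lambda_c$, and set
\begin{align}
D_b(c)&=\lambda_c[b,c]&&\text{if $b$ has level greater than $i$},\label{d1}\\
D_{x_i}(c)&=\lambda_c[\sigma_{i-1},c]&&\text{if $i\geq2$},\label{d2}\\
D_{x_{i-1}}(c)&=\lambda_c[\tau_{i-2},c]&&\text{if $i\geq3$},\label{d3}\\
D_{y_i}(c)&=[x_{i+1},y_{i+1}]&&\text{if $i<h$},\label{d4}\\
D_{y_{i-1}}(c)&=[\tau_{i-2},\sigma_{i-1}]&&\text{if $i\geq2$}.\label{d5}
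\end{align}
All other values of the $D_b$ on generators are \emph{free}: they are arbitrary elements of $\Lambda^2V$.
\end{defn}

These families form an affine space $\cP$. Its coordinates are the $\lambda_c$ and the coefficients of the free values. Set
\[
P:=D_{y_1},\qquad Q:=D_{x_2},\qquad R:=D_{y_2}.
\]
The values of $P$, $Q$ and $R$ on all generators of level at least four are free.

By \eqref{d4}, $Px_1=Py_1=f:=[x_2,y_2]$. By \eqref{d5}, $Px_2=Py_2=0$, so $Pf=0$. Hence every family in $\cP$ satisfies
\begin{equation}\label{syz}
P^2[x_1,y_1]=P[f,y_1-x_1]=0.
\end{equation}

\subsection{Elimination of the generators}

\begin{prop}\label{elim}
Suppose that the coordinates of $\cD\in\cP$ are algebraically independent over $\Q$. Then every just infinite quotient $\fq$ of $F(V)$ in which $[x_1,y_1]=0$ is solvable.
\end{prop}
\begin{proof}
Suppose that $\fq$ is not solvable. Call a generator \emph{alive} if its image in $\fq$ is nonzero. The parameter $\lambda_c$ occurs only in the values of the derivations on $c$. So Lemma \ref{comm}, with $\F$ generated by the other coordinates, and Lemma \ref{prime} give the following rule.

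\begin{quote}
($\dagger$) Let $c\neq c'$ be generators of level at most $h$ which commute in $\fq$. Suppose that for every other alive generator $l$ there is $E_l\in\cD$ with $E_l(c)=\lambda_c[l,c]$ and $E_l(c')=\lambda_{c'}[l,c']$ in $\fq$. Then $c$ and $c'$ are not both alive.
\end{quote}

We prove the following statement by induction on $i$, for $1\leq i\leq h$.

\begin{quote}
$(S_i)$ In $\fq$ we have $[x_i,y_i]=0$. At most one generator of level $i-1$ is alive, and at most one generator of level $\leq i-2$ is alive.
\end{quote}

Statement $(S_1)$ is the hypothesis. Assume $(S_i)$. An alive generator of level $i-1$ equals $\sigma_{i-1}$ in $\fq$, and an alive generator of smaller level equals $\tau_{i-2}$. So by \eqref{d1}--\eqref{d3}, rule ($\dagger$) applies to $x_i,y_i$, and one of them is zero in $\fq$. Applying \eqref{d4} and \eqref{d5} to this generator gives
\[
[x_{i+1},y_{i+1}]=0\quad(\text{if }i<h),\qquad[\tau_{i-2},\sigma_{i-1}]=0\quad(\text{if }i\geq2).
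\]

Suppose that there are alive generators $c$ of level $\leq i-2$ and $c'$ of level $i-1$. They commute, by the second equation. All other alive generators have level at least $i$, so ($\dagger$) applies to $c,c'$ by \eqref{d1}. This is a contradiction. Thus at most one generator of level $\leq i-1$ is alive, which proves $(S_{i+1})$ if $i<h$.

For $i=h$, the same argument shows that some generator $c$ of level $h$ is zero in $\fq$, and that at most three generators are alive. Let $V_0\subset V$ be the span of the alive generators. The free values $P(c),Q(c),R(c)$ vanish in $\fq$, and so do their coordinate projections to $\Lambda^2V_0$. Since $\dim\Lambda^2V_0\leq3$, algebraic independence implies that these projections span $\Lambda^2V_0$. Hence $\fq$ is abelian, a contradiction.
\end{proof}

\section{The solvable case}\label{countsec}

\subsection{Fox derivatives}
Embed $F=F(V)$ in the tensor algebra of $V$. Given a basis $(v_i)$ of $V$, each $f\in F$ can be written uniquely as $\sum_if_iv_i$, with $f_i$ in the tensor algebra. For $\xi\in V^*$, let $f_i(\xi)$ be the scalar obtained by substituting $\xi(v)$ for each $v\in V$, and put
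\[
\nabla_\xi f:=\sum_if_i(\xi)\,v_i\in V.
\]
Extend $\xi$ to $F$ by zero on $[F,F]$. Then $\nabla_\xi$ is the identity on $V$, and
\begin{equation}\label{cocycle}
\nabla_\xi[f,f']=\xi(f)\nabla_\xi f'-\xi(f')\nabla_\xi f.
\end{equation}
If $\xi\neq0$, then $\nabla_\xi$ maps both $\Lambda^2V$ and $[F,F]$ onto $\ker\xi$. We prove the following criterion in Appendix \ref{app}.

\begin{prop}\label{crit}
Let $\fr\subseteq[F,F]$ be a graded ideal such that $\nabla_\xi\fr=\ker\xi$ for all nonzero $\xi\in V^*$. Then every solvable quotient of $F/\fr$ is finite-dimensional.
\end{prop}

For a derivation $D$ with image in $[F,F]$, define $J_D=J_D(\xi):V\to\ker\xi$ by $J_D(v):=\nabla_\xi(Dv)$. Then
\begin{equation}\label{chain}
\nabla_\xi(Df)=J_D(\nabla_\xi f),\qquad J_{[D,D']}=[J_D,J_{D'}].
\end{equation}
Indeed, both sides of the first equation satisfy the rule \eqref{cocycle} as functions of $f$, and they agree on $V$. The second equation follows from the first.

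\begin{rem}
The relations $\Theta(V)$ cannot be omitted from Theorem \ref{ost}. Choose $\xi$ and $v$ with $\xi(x)=\xi(y)=0$ and $\xi(v)=1$. By \eqref{cocycle} and \eqref{chain}, $\nabla_\xi$ vanishes on $\ldp[x,y]\rdp_\cD$, whatever $\cD$ is. But $\nabla_\xi((\ad v)^nx)=x$ for all $n$. So this ideal has infinite codimension.
\end{rem}

\subsection{A dimension count}

\begin{prop}\label{count}
For every $\cD$ in a dense Zariski open subset of $\cP$, the following holds for all nonzero $\xi\in V^*$. No proper subspace $N\subsetneq\ker\xi$ is preserved by $J_P,J_Q,J_R$ and contains the image of $(\ad J_P)^3J_Q$.
\end{prop}
\begin{proof}
Let $V'$ be the span of the six generators of level at most three, and $V''$ the span of the others. Fix all coordinates on $\cP$ except the values of $P,Q,R$ on $V''$. These values range over $\cT:=\Hom(V'',\Lambda^2V)^3$.

We show that, for each fixed $\xi\neq0$, the points of $\cT$ admitting a subspace $N$ as in the statement form a set of codimension at least $g$. This suffices. Indeed, the condition is constructible and depends only on the line through $\xi$, and these lines form a variety of dimension $g-1$.

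Put $E:=\ker\xi$. The restrictions of $J_P,J_Q,J_R$ to $V'$ are fixed. Their restrictions to $V''$ define a surjective linear map $\cT\to\Hom(V'',E)^3$. So if $v_1,\ldots,v_j\in V$ are independent modulo $V'$, their images under the three operators define a surjective affine map $\cT\to E^{3j}$.

\emph{Case 1: $N\not\subseteq V'$.} Put
\[
k:=\dim(N\cap V'),\qquad j:=\dim N-k\geq1,\qquad m:=\dim E/N\geq1,
\]
so that $j+k+m=g-1$. By choosing first $N\cap V'$ and then $N$, we see that the subspaces with these invariants form a variety of dimension at most $k(6-k)+jm$. Each of them contains $j$ vectors independent modulo $V'$. Requiring that the three operators send these vectors into $N$ imposes $3jm$ independent conditions on $\cT$. Since $jm\geq j+m-1=g-2-k$, this case occurs in codimension at least
\[
2jm-k(6-k)\geq2g-20+(k-4)^2\geq g.
\]

\emph{Case 2: $N\subseteq V'$.} Write $E=(E\cap V')\oplus W$, and put $e:=\dim W\geq g-7\geq13$. The restrictions of $J_P,J_Q$ to $W$ define a surjective affine map $\cT\to\Hom(W,E)^2$. Fix their components $W\to E\cap V'$, and let $X,Y\in\End(W)$ be their components $W\to W$.

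The component $W\to W$ of $(\ad J_P)^3J_Q$ must vanish. It equals $(\ad X)^3Y$ plus terms of degree less than four in the entries of $X$ and $Y$. Intersecting projective closures with the hyperplane at infinity shows that the solutions $(X,Y)$ form a set of dimension at most that of the cone
\[
C:=\{(X,Y)\in\End(W)^2\mid(\ad X)^3Y=0\}.
\]
The matrices $X$ whose centralizer has dimension $\nu$ form a set of dimension at most $e+(e^2-\nu)$, because there are finitely many conjugacy classes with a given characteristic polynomial. For such $X$, the kernel of $(\ad X)^3$ has dimension at most $3\nu$. So the codimension of $C$ is at least
\[
\min_\nu\bigl(\nu-e+\max(e^2-3\nu,0)\bigr)\geq\frac{e(e-3)}{3}\geq\frac{10(g-7)}{3}\geq g.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{ost} and hence Theorem \ref{mt}}\label{finsec}

\subsection{Proof of Theorem \ref{ost}}
Choose $\cD$ in the open set of Proposition \ref{count}, with coordinates algebraically independent over $\Q$. This is possible because $\C$ is uncountable. Put $x:=x_1$ and $y:=y_1$. Part (i) is \eqref{syz}.

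For (ii), let $\fr:=\ldp[x,y],\Theta(V)\rdp_\cD$, and let $\xi\neq0$. By \eqref{chain}, the subspace $\nabla_\xi\fr\subseteq\ker\xi$ is preserved by $J_P,J_Q,J_R$, and it contains the image of $J_\Theta=(\ad J_P)^3J_Q$. So it equals $\ker\xi$. By Proposition \ref{crit}, all solvable quotients of $F(V)/\fr$ are finite-dimensional.

If $\fr$ had infinite codimension, $F(V)/\fr$ would have a just infinite quotient. That quotient would be solvable by Proposition \ref{elim}, a contradiction.\qed

\subsection{The deformation and the divided relation}
Let $d\geq40$, and let $A,B$ be complex vector spaces of dimensions $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$. Apply Theorem \ref{ost} to each. Call the resulting pairs of vectors $a_1,a_2\in A$ and $b_1,b_2\in B$, and put
\[
u:=[a_1,a_2],\qquad w:=[b_1,b_2].
\]
Let $\cD=(P,Q,\ldots)$ and $\Theta$ be the derivations obtained for $B$. Since $\dim A\geq\dim B-1$, there is a linear map $a\mapsto\phi_a$ from $A$ onto the span of $\cD$, with $\phi_{a_1}=P$ and $\phi_{a_2}=Q$. Choose derivations $\psi_b$ of $F(A)$, for $b\in B$, in the same way.

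Let $\cO:=\C[[\eps]]$, with fraction field $\K$, and let $\theta\in\C^\times$. Define $\fg^\theta$ to be the Lie algebra over $\K$ generated by $A\oplus B$, with relations
\begin{equation}\label{rels}
[a,b]=\eps\,\phi_a(b)-\eps\,\psi_b(a)\quad(a\in A,\ b\in B),\qquad w=\theta u.
\end{equation}
Letting $a$ and $b$ run over bases, we get $r_d$ quadratic relations. The construction is symmetric under exchanging $A$ with $B$, $\phi$ with $\psi$, and $\theta$ with $\theta^{-1}$.

Let $\cA$, $\cA'$ and $\cB$ be the $\cO$-subalgebras of $\fg^\theta$ generated by $A$, by $\eps^{-1}A$ and by $B$, respectively. Thus $\cA'_n=\eps^{-n}\cA_n$. Let $\Lambda$ be the $\cO$-subalgebra generated by $\cA'$ and $\cB$. The graded pieces of all these algebras are finitely generated $\cO$-modules.

To describe $\Lambda$, let $\fp$ be the Lie algebra over $\C[t]$ generated by $A\oplus B$, with relations
\[
[a,b]=\phi_a(b)-t\,\psi_b(a).
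\]
Then $\fp/t\fp$ is the semidirect product $F(B)\rtimes F(A)$ defined by $\phi$. Since $\psi_b(a)$ and $u$ are quadratic in $A$, the relations \eqref{rels} give a homomorphism
\begin{equation}\label{pi}
\pi:\fp\to\Lambda,\qquad a\mapsto\eps^{-1}a,\quad b\mapsto b,\quad t\mapsto\eps^2,
\end{equation}
which kills $w-\theta tu$. The image of $\pi$ spans $\Lambda$ over $\cO$. So $\Lambda/\eps^2\Lambda$ is a quotient of $(F(B)\rtimes F(A))\otimes\cO/\eps^2\cO$. By Nakayama's lemma, and because $F(B)$ is an ideal in the semidirect product,
\begin{equation}\label{split}
\Lambda=\cA'+\cB,\qquad[B,\Lambda]\subseteq\cB+\eps^2\Lambda=\cB+\eps^2\cA'.
\end{equation}

\begin{lemma}\label{divided}
For all but finitely many $\theta$, there is an $n_0\geq1$ with $\cB_{n_0}\subseteq\eps\Lambda$.
\end{lemma}
\begin{proof}
By Theorem \ref{ost}.(i), the element $(\ad a_1)^2w$ vanishes in $\fp/t\fp$. So it equals $t\gamma$ for some $\gamma\in\fp_4$, which we choose independently of $\theta$. The following consequence of the last relation is therefore divisible by $t$:
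\[
(\ad a_1)^2(w-\theta tu)=t\bigl(\gamma-\theta(\ad a_1)^3a_2\bigr).
\]
Since $\Lambda$ has no $\eps$-torsion, $\pi$ kills the divided relation $\gamma-\theta(\ad a_1)^3a_2$.

Let $\bar\gamma$ be the image of $\gamma$ in $F(B)\rtimes F(A)$, and bracket the divided relation with elements of $B$. We find that the kernel of $F(B)\to\Lambda/\eps\Lambda$, which is a stable ideal, contains
\[
\fr_\kappa:=\ldp\,w,\ \Theta(b)-\kappa[\bar\gamma,b]\ \ (b\in B)\,\rdp_\cD,\qquad\kappa:=\theta^{-1}.
\]
This formula defines a graded ideal of $F(B)$ for every $\kappa\in\C$. Each of its graded pieces is spanned by finitely many vectors depending polynomially on $\kappa$. By Theorem \ref{ost}.(ii), $\fr_0$ contains some $F(B)_{n_0}$. Hence so does $\fr_\kappa$, for all but finitely many $\kappa$.
\end{proof}

\begin{lemma}\label{contract}
If $\cB_{n_0}\subseteq\eps\Lambda$, then $\cB_n\subseteq\eps\cA_n$ for all $n\geq2n_0$.
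\end{lemma}
\begin{proof}
By \eqref{split}, $\cB_{n_0}\subseteq\eps\cB_{n_0}+\eps\cA'_{n_0}$. So $\cB_{n_0}\subseteq\eps\cA'_{n_0}$, by Nakayama's lemma.

Suppose that $\cB_n\subseteq\eps^j\cA'_n$ with $j\geq1$. Then \eqref{split} gives
\[
\cB_{n+1}=[B,\cB_n]\subseteq\eps^j\cB_{n+1}+\eps^{j+2}\cA'_{n+1},
\]
and so $\cB_{n+1}\subseteq\eps^{j+2}\cA'_{n+1}$, again by Nakayama's lemma. By induction, for all $n\geq n_0$,
\[
\cB_n\subseteq\eps^{1+2(n-n_0)}\cA'_n=\eps^{1+n-2n_0}\cA_n.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{mt}}
Choose $\theta$ so that the conclusion of Lemma \ref{divided} holds, both as stated and with $A$ and $B$ exchanged. By Lemma \ref{contract} and its mirror image, for large $n$ we have
\[
\cB_n\subseteq\eps\cA_n\subseteq\eps^2\cB_n.
\]
So $\cA_n=\cB_n=0$. By \eqref{split}, these modules span $\fg^\theta_n$ over $\K$. Hence $\fg^\theta_n=0$.

The condition that $r_d$ quadratic relations on $d$ generators define a Lie algebra vanishing in degree $n$ says that a certain matrix has full rank. The entries of this matrix are integral linear forms in the coefficients of the relations. We have found a point over $\K$ at which one of its maximal minors is nonzero. That minor is therefore nonzero at some integer point. The corresponding Lie ring $\fg$ satisfies $(\fg\otimes\kk)_n=0$ whenever the value of the minor is nonzero in $\kk$.\qed

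\appendix
\section{Solvable quotients of graded Lie algebras}\label{app}

Here we prove Proposition \ref{crit}. For metabelian quotients, it is the familiar link between the vanishing of resonance and the finiteness of the Alexander invariant; cf.~\cite{PS}. To continue down the derived series we use the following theorem.

\begin{thm}[Gabber \cite{G}]\label{gabber}
Let $\fh$ be a finite-dimensional complex Lie algebra, and give $U(\fh)$ the Poincar\'e--Birkhoff--Witt filtration. Let $M$ be a finitely generated $U(\fh)$-module with a good filtration. Then the radical of the annihilator of $\gr M$ in $\Sym\fh$ is closed under the Poisson bracket.
\end{thm}

\begin{proof}[Proof of Proposition \ref{crit}]
Put $\fs_1:=[F,F]$ and $\fs_{k+1}:=\fr+[\fs_k,\fs_k]$. It suffices to show that each $\fs_k$ has finite codimension. This is clear for $k=1$. Suppose that it holds for $\fs:=\fs_k$, and put
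\[
\fh:=F/\fs,\qquad U:=U(\fh),\qquad S:=\Sym\fh,\qquad M:=\fs_k/\fs_{k+1}.
\]
We must show that $M$ is finite-dimensional. Note that $V$ embeds in $\fh$ and generates it.

For $f=\sum_if_iv_i\in F$, let $\partial f:=\sum_i\bar f_i\otimes v_i\in U\otimes V$, where $\bar f_i$ is the image of $f_i$ in $U$. By Shapiro's lemma, $H_1(\fs,\C)=H_1(F,U)$. This gives the standard isomorphism of $U$-modules
\[
\partial:\fs/[\fs,\fs]\xrightarrow{\ \sim\ }Z_U:=\ker(U\otimes V\to U).
\]
Hence $M\cong Z_U/B_U$, where $B_U:=\partial\fr$. Give $Z_U$, $B_U$ and $M$ the filtrations induced from $U\otimes V$. These are good, and $\gr M=\gr Z_U/\gr B_U$.

We have $\gr Z_U\subseteq Z_S:=\ker(S\otimes V\to S)$. If $f\in\fr$ is homogeneous of degree $n$, then $\partial f$ lies in filtration degree $n-1$. Its class in $\Sym^{n-1}\fh\otimes V$ is the polynomial map
\[
\fh^*\to V,\qquad\zeta\mapsto\nabla_{\zeta|_V}f.
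\]
So $\gr B_U$ contains the submodule $B_S$ generated by these maps, and $\gr M$ is a subquotient of $Z_S/B_S$.

Let $\zeta\in\fh^*$ be a point with $\xi:=\zeta|_V\neq0$. Near $\zeta$, the map $S\otimes V\to S$ is surjective. So $Z_S$ is locally free there, with fiber $\ker\xi$ at $\zeta$. By hypothesis, $B_S$ spans this fiber. Thus $\zeta$ is not in the support of $Z_S/B_S$, nor in that of $\gr M$.

It follows that the radical of the annihilator of $\gr M$ contains $V$. By Theorem \ref{gabber}, it contains the Lie algebra generated by $V$, which is $\fh$. So the finitely generated $S$-module $\gr M$ is supported at the origin, and $M$ is finite-dimensional.
\end{proof}

\end{document}
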